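# Extensive chaos in random neural networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sompolinsky, Crisanti and Sommers predicted in 1988 that a network of $N$ neurons with independent Gaussian couplings is chaotic when its gain exceeds 1, with a number of positive Lyapunov exponents proportional to $N$. We prove this for the network with arbitrarily weak additive noise. The exponents are the infinite-time exponents of the finite network with fixed couplings. We also prove, at every gain and every positive noise level, that the stationary state obeys the mean-field equations as $N\to\infty$. In discrete time we justify the exchange of the long-time and large-size limits for the whole Lyapunov spectrum, and we compute the limiting spectrum of the classical discrete network.

## 1. Introduction

Let $J$ be an $N\times N$ matrix with independent $\mathcal N(0,1/N)$ entries. Let $\varphi=\tanh$, acting coordinatewise, and let $g,\sigma>0$. We study

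$$dX_t=(-X_t+gJ\varphi(X_t))\,dt+\sigma\,dB_t \tag{1}$$

and its discretization with step $\delta\in(0,1]$ and independent standard Gaussian vectors $\xi_t$,

$$X_{t+1}=(1-\delta)X_t+\delta gJ\varphi(X_t)+\sigma\sqrt\delta\,\xi_t. \tag{2}$$

Equation (1) is the basic example of the networks studied by Cabana and Touboul [7].

For each $J$ there is a unique invariant law, and $X$ always denotes the stationary solution. We write $\mathbb P$ for the joint law of $(J,X)$ and $\mathbb E_J$ for expectation given $J$.

Put $D_t=\operatorname{diag}\varphi'(X_t)$. The tangent flow of (1) solves $\partial_tU(t,s)=(-I+gJD_t)U(t,s)$ with $U(s,s)=I$. For (2) it is the ordered product of the matrices $(1-\delta)I+\delta gJD_t$. The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_N$ depend only on $J$, and

$$\lambda_1+\dots+\lambda_k=\lim_{T\to\infty}\frac1T\mathbb E_J\log\|\wedge^kU(T,0)\|=\inf_T\frac1T\mathbb E_J\log\|\wedge^kU(T,0)\|. \tag{3}$$

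### Previous results

The transition at $g=1$ and the extensivity of chaos were predicted in [23]. Noise was included in [16, 21], and the spectrum was computed numerically in [11]. Clark [9] and Wang and Dai [26] recently derived mean-field equations for the full spectrum of the noiseless network. Both derivations use the stationary mean-field description as an input and explicitly assume an exchange of limits.

The rigorous theory of these networks consists of large deviations, propagation of chaos and universality on bounded time intervals, from initial data independent of $J$ [5, 17, 7, 10, 1, 24]. It does not control the invariant law or give lower bounds on (3). Positive exponents have been proved for other noisy systems in regimes of strong expansion or weak damping [6, 4]. To my knowledge, even $\lambda_1>0$ had not been proved for (1) at large $N$, for any fixed $g$.

### Results

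**Theorem 1 (transition to chaos).** Consider (1).

(a) For every $g>1$ there are $c,\sigma_0>0$ with the following property. For each $\sigma\in(0,\sigma_0)$ there is $\varepsilon>0$ such that
$$\mathbb P(\lambda_{\lceil\varepsilon N\rceil}\ge c)\to1\qquad(N\to\infty).$$

(b) For every $g<1$ and $\eta>0$, and all sufficiently small $\sigma>0$, we have $\mathbb P(\lambda_1\le g-1+\eta)\to1$.

The next theorem covers both (1) and the case $\delta=1$ of (2). In these two cases set, respectively,
$$(Kf)_t=\int_{-\infty}^te^{-(t-s)}f_s\,ds,\qquad (Kf)_t=f_{t-1}.$$
For a law $\mu$ on paths indexed by all times, let $Q_\mu$ be the centered Gaussian law with covariance

$$K(\sigma^2I+g^2F_\mu)K^*,\qquad F_\mu(t,s)=\int\varphi(x_t)\varphi(x_s)\,d\mu. \tag{4}$$

Here $I$ is the covariance of white noise. A *mean-field solution* is a law with $\mu=Q_\mu$. Write $\operatorname{emp}(X)=N^{-1}\sum_i\delta_{X_i}$, and give path space the topology of locally uniform convergence.

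**Theorem 2 (stationary state).** For all $g,\sigma>0$, the random measures $\operatorname{emp}(X)$ are tight, and every limit in law is almost surely a mean-field solution.

For a kernel $W$ in continuous time, define

$$G_W(s,t)=e^{-2(t-s)}\sum_{n\ge0}g^{2n}\int_{s<t_1<\dots<t_n<t}\ \int_{s<s_1<\dots<s_n<t}\ \prod_{j=1}^nW(t_j,s_j). \tag{5}$$

For a mean-field solution $Q$, let $G_Q$ correspond to $W(t,s)=E_Q[\varphi'(x_t)\varphi'(x_s)]$. This is the mean-square growth of a perturbation in the two-replica calculation of [23, 21]. Taking the infimum and supremum over mean-field solutions, put
$$\lambda_-=\liminf_{T\to\infty}\inf_Q\frac{\log G_Q(0,T)}{2T},\qquad \lambda_+=\limsup_{T\to\infty}\sup_Q\frac{\log G_Q(0,T)}{2T}.$$
Both numbers lie in $[-1,g-1]$.

**Theorem 3 (edge of the spectrum).** Consider (1) with any $g,\sigma>0$. For every $\eta>0$ and all sufficiently small $\varepsilon>0$,
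$$\mathbb P(\lambda_--\eta\le\lambda_{\lceil\varepsilon N\rceil}\le\lambda_++\eta)\to1.$$

**Theorem 4 (full spectrum in discrete time).** Consider (2) with any $g,\sigma>0$.

(a) There is $C=C(g,\sigma,\delta)$ such that, with probability tending to one, simultaneously for all $k$ and $T\ge1$,
$$0\le\frac1T\mathbb E_J\log\|\wedge^kU(T,0)\|-\sum_{i\le k}\lambda_i\le\frac{CN}T.$$

(b) Let $\delta=1$ and $\gamma\sim\mathcal N(0,1)$. Let $q$ be the unique solution of $q=\sigma^2+g^2E\varphi(\sqrt q\gamma)^2$, and put $d=\varphi'(\sqrt q\gamma)$. For $u\in(0,1)$, define $s(u)>0$ by $E[d^2/(d^2+s(u))]=u$. Then
$$\lambda_{\lceil uN\rceil}\to\tfrac12\log\big(g^2u\,s(u)\big)\quad\text{in probability}.$$
In particular, the limiting fraction of positive exponents is nonzero exactly when $g^2Ed^2>1$.

The last condition is the threshold predicted in [16].

**Scope.** Noise is essential to the proofs, and the constant $\varepsilon$ in Theorem 1 depends on $\sigma$. I do not prove that continuous-time mean-field solutions are unique or stationary, so the equality $\lambda_-=\lambda_+$ remains open. Except in Theorem 1(b), $o(N)$ outlying exponents are not excluded.

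**Method.** Section 2 gives matrix estimates that hold for all paths $D_t$ at once, so the dependence of $D_t$ on $J$ causes no difficulty. Section 3 shows that a non-Gaussian stationary state would allow an auxiliary network to violate a finite-time large deviation bound. Section 4 proves that every mean-field solution is unstable when $g>1$ and $\sigma$ is small. Sections 5 and 6 resample the noise over short windows to prevent expanded directions from subsequently contracting. This role of noise is in the spirit of [6].

**Notation.** We write $\|v\|_N^2=N^{-1}\sum v_i^2$ and $\operatorname{tr}=N^{-1}\operatorname{Tr}$. A star denotes the transpose, and $H$ denotes relative entropy. For kernels, $\preceq$ is the positive semidefinite order and $\circ$ is the pointwise product. The constants $c,C$ may change from line to line.

## 2. Matrix estimates uniform in the gains

We use the Fock model of a circular element; see [19] for background. Let $\mathcal A$ be the space of diagonal matrices with inner product $\operatorname{tr}(DD')$. It acts on the first factor of
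$$\bigoplus_{n\ge0}\mathcal A\otimes(\mathbb R^2\otimes\mathcal A)^{\otimes n}.$$
Put $\ell_j\psi=I\otimes e_j\otimes\psi$ for $j=1,2$, so that $\ell_j^*D\ell_k=1_{j=k}\operatorname{tr}D$. Let $\mathbf c=\ell_1+\ell_2^*$, and let $\tau$ be the state given by the vector $I\in\mathcal A$.

The value of $\tau$ on a word is a sum over noncrossing pairings of letters $\mathbf c$ with letters $\mathbf c^*$. Each face of a pairing contributes the normalized trace of the product of its diagonal matrices.

**Lemma 1.** There are $\alpha\in(0,1/8)$ and sets $\mathcal J_N\subset\{\|J\|\le3\}$ with $\mathbb P(J\in\mathcal J_N)\to1$ such that the following hold.

(a) Fix a word in $J$, $J^*$ and diagonal matrices of norm at most 1. Its normalized trace differs by $o(1)$ from $\tau$ of the same word in $\mathbf c,\mathbf c^*$, uniformly over $J\in\mathcal J_N$ and over the diagonal matrices.

(b) If $J\in\mathcal J_N$ and $w$ has at most $\alpha N$ nonzero coordinates, then at least $N/2$ coordinates of $Jw$ have modulus at least $\|w\|_N/10$.

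*Proof.* Recall that $\mathbb P(\|J\|>3)\le e^{-cN}$.

(a) By Wick's formula, the expected trace equals the value of $\tau$ up to $O(1/N)$, uniformly in the diagonal matrices. On $\{\|J\|\le3\}$ the trace is $O(N^{-1/2})$-Lipschitz in the Frobenius norm. Gaussian concentration, applied to a Lipschitz extension, bounds the probability of a deviation $\epsilon$ on this set by $2e^{-c\epsilon^2N^2}$ for large $N$. The diagonal matrices have an $\epsilon$-net of size $e^{O(N)}$ in operator norm. Take a union bound, and then let $\epsilon\to0$ and the word length grow sufficiently slowly.

(b) For fixed $w$ with $\|w\|_N=1$, the vector $Jw$ is standard Gaussian. With probability at least $1-e^{-cN}$, at least $3N/4$ of its coordinates have modulus at least $1/5$. For small $\alpha$, the sparse unit vectors have a $1/60$-net of size at most $e^{cN/2}$. Moving $w$ by $1/60$ changes at most $N/4$ coordinates of $Jw$ by more than $1/10$. ∎

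Let $w=JD_n\cdots JD_1$ and $w'=JD'_m\cdots JD'_1$, with $n,m\ge0$. By part (a), both $\operatorname{tr}(Dww'^*)$ and $\operatorname{tr}(D(wJ)^*w'J)$ equal

$$1_{n=m}\operatorname{tr}D\prod_{j=1}^n\operatorname{tr}(D_jD_j')+o(1). \tag{6}$$

Suppose $0\le W\le1$ pointwise, and let $G^{(n)}$ be the $n$th term of (5). Then

$$G(s,r)G(r,t)\le G(s,t),\qquad G(s,t)\ge e^{-2(t-s)},\qquad G^{(n)}(s,t)\le e^{-2(t-s)}\frac{(g(t-s))^{2n}}{n!^2}. \tag{7}$$

For the first inequality, keep only the configurations with equally many $t_j$ and $s_j$ below $r$.

**Lemma 2.** Fix $T\ge1$. For a measurable diagonal path $0\le D_t\le I$, let $M$ be the propagator of $-I+gJD_t$ over $[0,T]$. Put $W(t,s)=\operatorname{tr}(D_tD_s)$ and $G=G_W(0,T)$. The following hold uniformly over $J\in\mathcal J_N$ and all such paths.

(a) For every coordinate projection $P$, $\operatorname{tr}(P(MJ)^*MJ)=G\operatorname{tr}P+o(1)$.

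(b) All but $o(N)$ singular values of $M$ are at most $CT^2\sqrt G$, where $C=C(g)$.

*Proof.* Part (a) follows from (6) and the uniformly convergent Dyson series.

Part (b) is a Haagerup-type inequality (compare [15]). Let $u,u^+,u^-$ be the propagators with $J$ replaced by $\mathbf c,\ell_1,\ell_2^*$. Since $\ell_2^*D\ell_1=0$,
$$u(T,0)=u^-(T,0)+g\int_0^Tu^+(T,r)\,\ell_1D_r\,u^-(r,0)\,dr.$$
On any interval, the terms of degree $n$ satisfy
$$(u_n^+\ell_1)^*(u_n^+\ell_1)=u_n^-(u_n^-)^*=G^{(n)}\,\mathrm{Id}.$$
On intervals of length at most $T$ we have $\sum_n\sqrt{G^{(n)}}\le C\sqrt{TG}$. To see this, use Cauchy–Schwarz for $n\le CT$ and (7) for the remaining terms. The first inequality in (7) now gives $\|u(T,0)\|\le CT^2\sqrt{G(0,T)}$.

By Lemma 1, $\operatorname{tr}(M^*M)^p\le\|u(T,0)\|^{2p}+o(1)$ for each fixed $p$. Double $C$, apply Markov's inequality, and let $p\to\infty$. ∎

## 3. The stationary state

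This section treats (1) and the case $\delta=1$ of (2) together. In discrete time, integrals over time are sums. Let $K_+=K1_{[0,\infty)}$. Put $\chi_t=e^{-|t|}$ in continuous time and $\chi_t=1_{t=0}$ in discrete time. For $t\ge0$,
$$(Kf)_t=\chi_t(Kf)_0+(K_+f)_t.$$
An *activation* is a jointly continuous function $f_t(y)$, smooth in $y$, with $|f_t|,|f_t'|,|f_t''|\le1$.

### 3.1 Two finite-time lemmas

The first lemma is a version of the large deviation upper bound of [5, 17, 7].

**Lemma 3.** Let $Z_i$ be independent copies of a continuous centered Gaussian process on $[0,T]$, independent of $J$. Let $f$ be an activation, and let $y=Z+gK_+Jf(y)$. Suppose that every neighborhood $O$ of a law $\nu$ satisfies
$$\limsup_N\frac1N\log\mathbb P(\|J\|\le3,\ \operatorname{emp}(y)\in O)\ge-a.$$
Then $H(\nu\mid Q')\le a$, where $Q'$ is centered Gaussian with covariance
$$\operatorname{Cov}Z+g^2K_+FK_+^*,\qquad F(t,s)=\int f_t(y_t)f_s(y_s)\,d\nu.$$

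*Proof.* Fix a bounded Lipschitz function $\psi$ of the values at finitely many points of a dyadic grid of $[0,T]$. Refine the grid to mesh $\epsilon$, and let $\lfloor s\rfloor$ be the last grid point not exceeding $s$. In discrete time, keep the integer grid and treat $\epsilon$ as a small parameter. With new independent standard Gaussian vectors $\xi_t$, define on the grid
$$y^\epsilon_t=Z_t+\epsilon\xi_t+gJ\big(K_+[f_{\lfloor\cdot\rfloor}(y^\epsilon_{\lfloor\cdot\rfloor})]\big)_t.$$

Intersect the event in the hypothesis with the independent event $\max_t\|\xi_t\|_N\le2$, whose probability tends to one. The quantity
$$\int_0^T\|f_s(y_s)-f_{\lfloor s\rfloor}(y_{\lfloor s\rfloor})\|_N^2\,ds$$
is a continuous function of $\operatorname{emp}(y)$. For sufficiently small $O$, Gronwall's lemma therefore gives $\max_t\|y^\epsilon_t-y_t\|_N\le\omega$. Here $\omega$ denotes any quantity that tends to zero with $\epsilon$ and is independent of $N$.

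Consequently $N^{-1}\sum_i\psi(y_i^\epsilon)\ge\nu(\psi)-\omega$. Also, the normalized Gram matrix $\Gamma$ of the vectors $f_t(y_t^\epsilon)$ lies in the compact set of positive semidefinite matrices whose entries are within $\omega$ of those of $F$.

The map from $Z+\epsilon\xi$ to $y^\epsilon$ is triangular with Jacobian one. Integrating over the independent rows of $J$ shows that $y^\epsilon$ has density $\prod_ip_{\Sigma(\Gamma)}(y_i^\epsilon)$. Here $p_\Sigma$ is the centered Gaussian density with covariance $\Sigma$, and
$$\Sigma(\Gamma)=\operatorname{Cov}Z+\epsilon^2I+g^2K_+\Gamma K_+^*,$$
with $\Gamma$ extended as a step function.

Cover the compact set by finitely many balls, with centers $\Gamma_j$, on which $p_{\Sigma(\Gamma)}\le e^\epsilon p_{\Sigma_j}$. One may take $\Sigma_j=(1+\epsilon')\Sigma(\Gamma_j)$ with $\epsilon'\le\epsilon$ small. By Markov's inequality, our event has probability at most
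$$\sum_j\exp N\Big(\omega-\nu(\psi)+\log\int e^\psi p_{\Sigma_j}\Big).$$
Each logarithm is within $\omega$ of $\log Q'(e^\psi)$. Hence $\nu(\psi)-\log Q'(e^\psi)\le a$. Take the supremum over $\psi$. ∎

The second lemma allows the center of the initial condition to depend arbitrarily on $J$.

**Lemma 4.** Fix matrices $J\in\mathcal J_N$, vectors $b$ with $\|b\|_N$ bounded, a number $v>0$ and an activation $f$. For a standard Gaussian vector $\xi$, let
$$y=\chi\,(b+\sqrt v\,\xi)+gK_+Jf(y)\quad\text{on }[0,T].$$
Put $m_t=Ey_t$, $A^N(t,s)=\operatorname{tr}\operatorname{Cov}(y_t,y_s)$ and $\Phi^N(t,s)=\operatorname{tr}\operatorname{Cov}(f_t(y_t),f_s(y_s))$. Then, uniformly on $[0,T]^2$,

$$A^N=v\,\chi\otimes\chi+g^2K_+\Phi^NK_+^*+o(1). \tag{8}$$

At any fixed finite set of times, the bounded-Lipschitz distance between the law of $y_i-m_i$ and $\mathcal N(0,A^N)$ tends to zero on average over $i$.

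*Proof.* We use Stein's method as in [8]. Let $\xi^\rho=\rho\xi+\sqrt{1-\rho^2}\,\xi'$, where $\xi'$ is an independent copy of $\xi$. The Gaussian covariance identity reads

$$\operatorname{Cov}(\psi_1(\xi),\psi_2(\xi))=\int_0^1E[\nabla\psi_1(\xi)\cdot\nabla\psi_2(\xi^\rho)]\,d\rho. \tag{9}$$

We have $\nabla y_t=\sqrt v\,U_t$, where $U_t$ is the tangent flow with gains $D_t=\operatorname{diag}f_t'(y_t)$. A superscript $\rho$ denotes evaluation at $\xi^\rho$. By (6),
$$\operatorname{tr}\big(JD_tU_t(JD_s^\rho U_s^\rho)^*\big)=\operatorname{tr}\big(D_tU_t(D_s^\rho U_s^\rho)^*\big)+o(1),\qquad \operatorname{tr}(JD_tU_t)=o(1).$$
Together with (9), these give (8).

For smooth $\psi$, identity (9) also gives
$$\operatorname{Cov}\big(\psi(y_i(t_1),\dots,y_i(t_r)),\,y_i(s)\big)=\sum_jE[\partial_j\psi\ \Theta_i(t_j,s)],$$
where
$$\Theta_i(t,s)=v\int_0^1E_{\xi'}[U_t(U_s^\rho)^*]_{ii}\,d\rho.$$
Let $\bar\Theta$ be the average of the $\Theta_i$. Taking $D$ in (6) to be a matrix of signs shows that $N^{-1}\sum_i|\Theta_i-\bar\Theta|\to0$ uniformly. Moreover, $\bar\Theta$ has mean $A^N$ and is $O(N^{-1/2})$-Lipschitz in $\xi$. Thus
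$$N^{-1}\sum_iE|\Theta_i-A^N|\to0.$$

Now take $\psi$ to be a complex exponential. The characteristic function of $y_i-m_i$ satisfies the differential equation of the Gaussian characteristic function, with an error whose average over $i$ tends to zero locally uniformly. The last assertion follows. ∎

### 3.2 Proof of Theorem 2

Write

$$X=Z+gJu,\qquad u=K\varphi(X), \tag{10}$$

where the $Z_i$ are independent stationary Gaussian processes with covariance $\sigma^2KK^*$. Since $|u_i|\le1$, and $|\dot u_i|\le2$ in continuous time, tightness follows from the bound $\|J\|\le3$.

Pass to a subsequence along which the law of $\operatorname{emp}(X)$ converges to $\Pi$. This law is invariant under time shifts. For each $\mu\in\operatorname{supp}\Pi$, a diagonal argument gives events $\mathcal E_N\subset\{J\in\mathcal J_N\}$ with $\mathbb P(\mathcal E_N)\ge1/N$ for large $N$, on which, uniformly,

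$$\operatorname{emp}(X)\to\mu,\qquad N^{-1}Z_t\cdot Z_s\to\sigma^2KK^*(t,s)\quad\text{for each pair of rational times}. \tag{11}$$

**Step 1: $H(\mu\mid Q_\mu)<\infty$.**

For $\|J\|\le3$ and $0\le\psi\le1$, we claim that

$$(\mathbb E_J\psi(X_0))^2\le e^{CN}E\psi(Z_0). \tag{12}$$

In continuous time,
$$X_0=e^{-1}Z_{-1}+\int_{-1}^0e^s(\sigma\,dB_s+\beta_s\,ds),\qquad \beta_s=gJ\big(\varphi(X_s)+e^{-1-s}u_{-1}\big).$$
The drift $\beta$ is adapted and $\|\beta_s\|_N\le6g$, so Girsanov's theorem and Cauchy–Schwarz give (12). In discrete time, $X_0$ is $Z_0$ plus an independent shift of norm at most $3g$, and the same argument applies.

Start the network at a time $s$ from the law of $Z_s$, independently of $J$. By (12), its empirical measure on $[s,s+T]$ is close to $\mu$ with probability at least $e^{-CN}N^{-2}$. Lemma 3 bounds the corresponding relative entropy by $C$, independently of $s$ and $T$. As $s\to-\infty$, the Gaussian reference laws converge to $Q_\mu$ on each finite set of times. Lower semicontinuity gives $H(\mu\mid Q_\mu)\le C$.

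**Step 2: separating the persistent part of the trajectory.**

The following decomposition is modeled on the splitting into compact and weakly mixing parts in ergodic theory [12].

Write $Q=Q_\mu$, and let $\mathcal H$ be the closed span of the coordinates $x_t$ in $L^2(Q)$. The measure $\Pi(d\mu)Q_\mu(dx)Q_\mu(dx')$ is shift invariant. By the mean ergodic theorem, the kernels $T^{-1}\int_0^Tx_tx_t'\,dt$ converge in $L^2$ of this measure. Hence, along a fixed sequence $T_n$ and for $\Pi$-almost every $\mu$, they converge in Hilbert–Schmidt norm to a positive operator $S$ on $\mathcal H$.

Write $\operatorname{Av}$ for $\limsup_nT_n^{-1}\int_0^{T_n}dt$. Then $\langle Sa,a\rangle=\operatorname{Av}\langle x_t,a\rangle^2$ for $a\in\mathcal H$. Decompose
$$x_t=h_t+z_t,\qquad h_t\in(\ker S)^\perp,\quad z_t\in\ker S.$$
Under $Q$, the processes $h$ and $z$ are independent and Gaussian.

The construction commutes with time shifts. We may therefore use the following observation, which is proved by taking expectations.

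> **(S)** If $\Delta_t(\mu)\ge0$ is bounded and stationary under $\Pi$, and $\operatorname{Av}\Delta_t=0$ almost surely, then $\Delta_t=0$ almost surely for each $t$.

Call a bounded curve $a_t$ in a Hilbert space *diffuse* if $\operatorname{Av}|\langle a_t,b\rangle|=0$ for every $b$. Call it *confined* if $\operatorname{Av}\operatorname{dist}(a_t,\mathcal C)$ can be made arbitrarily small by choosing a compact set $\mathcal C$. Both properties are preserved by sums, by bounded linear maps and by $K$. A curve with both properties has $\operatorname{Av}\|a_t\|=0$.

The curve $z$ is diffuse by construction. To see that $h$ is confined, let $P_\epsilon$ be the finite-rank spectral projection $1_{S>\epsilon}$. The process $\|h_t-P_\epsilon x_t\|$ is stationary under $\Pi$ and decreases to zero as $\epsilon\downarrow0$. By Birkhoff's theorem, so does its time average.

Let $\psi_t$ be a fixed bounded Lipschitz function of $(h_{t+t_j},z_{t+t_j})_{j\le m}$. For every $r\in L^1(Q)$,

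$$\operatorname{Av}\big|E_Q\big[r\,(\psi_t-E_Q[\psi_t\mid h])\big]\big|=0. \tag{13}$$

Indeed, by density it suffices to take $r=e^{ia}$ with $a\in\mathcal H$. Conditioning on $h$ and applying (9) then bounds the expectation by $C\sum_j|\langle a,z_{t+t_j}\rangle|$.

Take $r=d\mu/dQ$ in (13), and apply (S) to a countable determining family of functions. It follows that, almost surely, *under $\mu$ the process $z$ is independent of $h$ and has the same law as under $Q$*. It remains to prove that the laws $\mu^h$ and $Q^h$ of $h$ agree.

Let $\Sigma_z$ be the covariance of $z$. Put
$$\varphi^{[a]}(y)=E\varphi(y+\sqrt a\gamma),\qquad \bar\varphi_t=\varphi^{[\Sigma_z(t,t)]},\qquad \bar u=K\bar\varphi(h).$$
We also write $u=K\varphi(x)$ for a single path. Let $\mathcal Z$ be the Gaussian space of one copy of the noise $Z$. By (4), the map $x_t\mapsto(gu_t,Z_t)$ extends to an isometry $V:\mathcal H\to L^2(\mu)\oplus\mathcal Z$. We claim that

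$$Vh_t=(g\bar u_t,0). \tag{14}$$

Consider the identity
$$Vh_t-(g\bar u_t,0)=(g(u_t-\bar u_t),Z_t)-Vz_t.$$
The right side is diffuse. For the term $u-\bar u$ this follows from (13), with $\psi_t=\varphi(x_t)$ and $r=b\,d\mu/dQ$ for $b\in L^2(\mu)$.

The left side is confined. Indeed, $\bar\varphi_t(P_\epsilon x_t)$ stays in a compact subset of $L^2(\mu)$. It approximates $\bar\varphi_t(h_t)$ in time average, because $\mu\ll Q$ and the $\bar\varphi_t$ are uniformly bounded and Lipschitz. Observation (S) and continuity in $t$ now give (14).

From now on, fix $\mu\in\operatorname{supp}\Pi$ for which these conclusions hold.

**Step 3: a covariance dominated by $\Sigma_z$.**

For $0\preceq A\preceq\Sigma_z$, define
$$\Phi(A)(t,s)=\sum_{k\ge1}E_\mu\big[\bar\varphi_t^{(k)}(h_t)\,\bar\varphi_s^{(k)}(h_s)\big]\frac{A(t,s)^k}{k!}.$$
Let $\zeta\sim\mathcal N(0,A)$ be independent of $h$. The Hermite expansion gives

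$$\Phi(A)(t,s)=E_\mu\operatorname{Cov}_\zeta\big(f_t(h_t+\zeta_t),f_s(h_s+\zeta_s)\big),\qquad f_t=\varphi^{[\Sigma_z(t,t)-A(t,t)]}. \tag{15}$$

By the Schur product theorem, $\Phi$ is monotone for $\preceq$. Each entry $\Phi(A)(t,s)$ is a 1-Lipschitz function of $A(t,s)$, since its derivative is an expectation of a product of two values of $\varphi'$. By (14), $Vz_t=(g(u_t-\bar u_t),Z_t)$, and therefore

$$\Sigma_z=K\big(\sigma^2I+g^2\Phi(\Sigma_z)\big)K^*. \tag{16}$$

Put $v=\sigma^2/(2+g^2)$. On the whole time axis, define
$$A_0=v\,\chi\otimes\chi,\qquad A_{n+1}=A_0+g^2K_+\Phi(A_n)K_+^*.$$
We have $A_0\preceq2vKK^*\preceq\Sigma_z$. In continuous time the first inequality follows from $\chi=K(2e^s1_{s<0})$, and in discrete time it is immediate.

Suppose that $A_n\preceq\Sigma_z$. Since $A_n(t,s)=A_0(t,s)$ unless $t,s>0$,
$$1_+\Phi(A_n)1_+=1_+\Phi(A_0)1_++\Phi(A_n)-\Phi(A_0)\preceq vI+\Phi(\Sigma_z).$$
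Here $1_+=1_{[0,\infty)}$, and we used that the positive operator $1_+\Phi(A_0)1_+$ has trace at most $v$. By (16), $A_{n+1}\preceq\Sigma_z$.

The Picard iterates $A_n$ converge locally uniformly. Their limit satisfies

$$A=v\,\chi\otimes\chi+g^2K_+\Phi(A)K_+^*,\qquad 0\preceq A\preceq\Sigma_z. \tag{17}$$

Fix this $A$, together with $f$ and $\zeta$ from (15). Let $\nu$ be the law of $(h_t+\zeta_t)_{t\ge0}$ when $h\sim\mu^h$.

**Step 4: an auxiliary network with empirical law $\nu$.**

Choose any sequence of outcomes in $\mathcal E_N$. We work in the space of bounded sequences of vectors, with norm $\limsup_N\|\cdot\|_N$, modulo null sequences. By (11), the map $\iota\psi=(\psi(X_i))_i$ extends from bounded continuous functions to an isometry from $L^2(\mu)$ into this space. It commutes with bounded Lipschitz functions. Call a sequence $w$ *negligible* if $\|1\wedge|w|\|_N\to0$.

By Step 1, $h_t\in L^2(\mu)$. Choose finite linear combinations $L_n$ of evaluations at rational times such that $L_n(x)\to h_t$ in $L^2(Q)$, and hence in $\mu$-probability. By (14), $L_n(u)\to\bar u_t$ in $L^2(\mu)$ and $\operatorname{Var}L_n(Z)\to0$. Apply $L_n$ to (10), and let $N\to\infty$ and then $n\to\infty$. This shows that $gJ\iota\bar u_t-\iota h_t$ is negligible.

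Set $b=\iota h_0$ and $\hat h=\chi b+gK_+J\iota\bar\varphi(h)$. Then $\hat h_t-\iota h_t$ is negligible for each $t\ge0$, and so

$$\hat h=\chi b+gK_+J\bar\varphi(\hat h). \tag{18}$$

Run the network of Lemma 4 with these $J,b,v,f$. Define
$$\Delta(t)=\sup_{s\le t}\limsup_N\|m_s-\hat h_s\|_N+\limsup_N\sup_{[0,t]^2}|A^N-A|.$$
All the curves involved are equicontinuous in time. Gaussian smoothing of $f_t$ with variance $A(t,t)$ gives exactly $\bar\varphi_t$. Thus Lemma 4, (15) and the bounds on $f'$ and $f''$ imply
$$\limsup_N\|Ef_t(y_t)-\bar\varphi_t(\hat h_t)\|_N\le C\Delta(t),\qquad \limsup_N|\Phi^N-\Phi(A)|(t,s)\le C\Delta(t\vee s).$$

Compare the equation for $m$ with (18), and compare (8) with (17). This gives $\Delta(t)\le C_T\int_{[0,t)}\Delta(s)\,ds$, so $\Delta=0$.

Empirical averages of bounded Lipschitz functions of finitely many $y_t$ are $O(N^{-1/2})$-Lipschitz in $\xi$, so they concentrate. Tightness holds as for (10). Therefore $\operatorname{emp}(y)\to\nu$ in probability on each interval $[0,T]$.

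**Step 5: comparing the two entropy costs.**

The initial law $\mathcal N(b,vI)$ has relative entropy $Na+o(N)$ with respect to $\mathcal N(0,vI)$, where
$$a=\frac{E_\mu h_0^2}{2v}<\infty.$$
Hence the auxiliary network started from $\mathcal N(0,vI)$ has its empirical measure in any given neighborhood of $\nu$ with probability at least $e^{-Na-o(N)}$.

The outcomes in $\mathcal E_N$ were arbitrary, so this bound is uniform over them. Since $\mathbb P(\mathcal E_N)\ge1/N$, it also holds after averaging over $J$. Apply Lemma 3 with Gaussian input $\sqrt v\,\chi\xi$, and let $T\to\infty$. We obtain

$$H(\nu\mid Q')\le a. \tag{19}$$

We now bound the left side from below. Put $w_t=y_t-\chi_ty_0$ and $\zeta_t'=\zeta_t-\chi_t\zeta_0$ for $t\ge0$. By (17), $\zeta'$ is independent of $\zeta_0\sim\mathcal N(0,v)$. Under $\nu$,
$$y_0=h_0+\zeta_0,\qquad w=h-\chi h_0+\zeta',\qquad h\sim\mu^h.$$
Under $Q'$, the variable $y_0\sim\mathcal N(0,v)$ is independent of $w$, and
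$$\operatorname{Cov}w=g^2K_+\big(E_\mu[\bar\varphi(h)\otimes\bar\varphi(h)]+\Phi(A)\big)K_+^*.$$
By (14) and (17), $w$ therefore has the same representation $h-\chi h_0+\zeta'$, but with $h\sim Q^h$.

In both cases, $h$ can be recovered from $w$ by the same measurable map. To see this, note that a vector of $\mathcal H$ orthogonal to all $x_t-\chi_tx_0$, $t\ge0$, lies in $\ker S$. Thus each $h_s$ is an $L^2(Q)$ limit of finite linear combinations $L_n(x-\chi x_0)$. Projecting gives
$$L_n(h-\chi h_0)\to h_s,\qquad L_n(z-\chi z_0)\to0.$$
Since $A\preceq\Sigma_z$, also $L_n(\zeta')\to0$. Hence $L_n(w)\to h_s$ in probability when $h\sim Q^h$, and by absolute continuity also when $h\sim\mu^h$.

In particular, the conditional law of $y_0$ given $w$ under $\nu$ is $\mathcal N(h_0,v)$. The chain rule and data processing give
$$H(\nu\mid Q')\ge H(\mu^h\mid Q^h)+a.$$
By (19), $\mu^h=Q^h$. Therefore $\mu=Q_\mu$. ∎

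## 4. Every mean-field solution is unstable

**Proposition 5.** In continuous time, for each $g>1$ there are $c,\sigma_0>0$ such that $\lambda_-\ge c$ for all $\sigma\in(0,\sigma_0)$.

*Proof.* We find $L=L(g)$ such that $\log G_Q(0,L)\ge1$ for every mean-field solution $Q$ when $\sigma$ is small. The class of solutions is shift invariant, so (7) then gives $\lambda_-\ge1/(2L)$. We assume $\sigma\le1$, and all constants depend only on $g$.

Let $x\sim Q$ have covariance $\Sigma$. Put
$$q_t=\Sigma(t,t),\qquad a_t=E\varphi'(x_t),\qquad R(t,s)=\operatorname{Cov}(\varphi'(x_t),\varphi'(x_s)).$$
By (4), we have $q_t\le C$, $a_t\ge c$ and $E(x_t-x_s)^2\le C|t-s|$. Choose $q_0,\kappa>0$ such that $ga_t-1\ge\kappa$ whenever $q_t\le q_0$.

Šidák's inequality [22] says that the events $\{|x_t|\le b\}$ and $\{|x_s|\le b'\}$ are nonnegatively correlated. Since $\varphi'$ is a decreasing function of $|x|$, it follows that $R\ge0$ pointwise.

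For $\beta\in[0,1]$, let $W_\beta=a\otimes a+\beta R$ and $G_\beta=G_{W_\beta}$, so that $G_1=G_Q$. Let $(t_j)_{j\le n}$ and $(s_j)_{j\le n'}$ be the ordered points of two independent Poisson processes of intensity $ga$ on $[s,t]$. With $r=R/(a\otimes a)\in[0,C]$, formula (5) becomes

$$G_\beta(s,t)=e^{2\int_s^t(ga-1)}\,E\Big[1_{n=n'}\prod_j\big(1+\beta r(t_j,s_j)\big)\Big]. \tag{20}$$

Put $\Lambda=2\int_0^L(ga-1)$. For large $L$ and $0\le s\le t\le L$, this gives

$$\log G_\beta(s,t)\ge2\int_s^t(ga-1)-C\log L,\qquad \log G_{1/L}(0,L)\le\Lambda+C. \tag{21}$$

Choose $p>0$ with $\kappa(1-p)-p\ge\kappa/2$. If $\{t\in[0,L]:q_t>q_0\}$ has measure at most $pL$, then $\Lambda\ge\kappa L$ and (21) finishes the proof. Assume from now on that its measure exceeds $pL$.

**First estimate: $G_{1/3}$ does not decay exponentially.**

Put $a_k(t)=E\varphi^{(k)}(x_t)$ and $F_k=(a_k\otimes a_k)\circ\Sigma^{\circ k}/k!\succeq0$. Since $\varphi$ is odd, the Hermite expansion gives
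$$F_Q=F_1+F_3+F_5+\cdots,\qquad R\circ\Sigma=3F_3+5F_5+\cdots.$$
Hence $F_Q\preceq W_{1/3}\circ\Sigma$.

Represent $x=Z+K\eta$, where $\eta$ is independent of $Z$ and has covariance $g^2F_Q$. On $[0,L]$, split $x$ into $K_+\eta$ and $Z+\chi(K\eta)_0$. Cauchy–Schwarz gives
$$\Sigma\preceq\mathcal T\Sigma+(1+L)\big(g^2\chi\otimes\chi+\operatorname{Cov}Z\big),\qquad \mathcal TA=(1+L^{-1})\,g^2K_+(W_{1/3}\circ A)K_+^*.$$
The map $\mathcal T$ preserves $\preceq$, and $\mathcal T^n\Sigma\to0$. Iterating, we find for $t\le L$ that
$$q_t\le(1+L)\Big(g^2\sum_n(1+L^{-1})^nG^{(n)}_{1/3}(0,t)+\sigma^2e^{CL}\Big)\le CL\big(G_{1/3}(0,t)+\sigma^2e^{CL}\big).$$
The last inequality uses (7) for the terms with $n>CL$.

Let $t_*$ be the last time in $[0,L]$ with $q_{t_*}\ge q_0$. If $\sigma$ is small enough in terms of $L$, then $G_{1/3}(0,t_*)\ge c/L$. On $(t_*,L]$ we have $ga\ge1$. By (7) and (21),

$$\log G_{1/3}(0,L)\ge-C\log L. \tag{22}$$

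**Second estimate: the kernel $R$ produces a gain.**

This is a pinning estimate (compare [14]). Divide $[0,L]$ into cells of a small fixed length, and call a cell *good* if it contains a time with $q_t>q_0$. By the uniform $L^2$ continuity of $x$, we have $r\ge c$ on $I\times I$ for every good cell $I$. The good cells have total length at least $pL$.

In (20), condition on $n=n'=\lfloor g\int_0^La\rfloor$. This event has probability at least $c/L$. The points are now the order statistics of two independent samples with density proportional to $a$. In particular $\operatorname{Var}t_j\le CL$, and the expected number of $t_j$ in good cells is at least $cL$.

Consider the pairs $(j,I)$ such that $I$ is good and lies within distance $C_1\sqrt L$ of $Et_j$. There are at most $CL^{3/2}$ such pairs. If $C_1$ is large, Chebyshev's inequality gives $\sum P(t_j\in I)\ge cL$, the sum being over these pairs. By Cauchy–Schwarz,
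$$\sum P(t_j\in I,\ s_j\in I)=\sum P(t_j\in I)^2\ge c\sqrt L.$$
Jensen's inequality in (20) yields

$$\log G_1(0,L)\ge\Lambda+c\sqrt L-C\log L. \tag{23}$$

**Conclusion.**

The function $G_\beta(0,L)$ is a power series in $\beta$ with nonnegative coefficients, so its logarithm is convex in $\log\beta$. By (21) and (23),
$$\log\frac{G_1(0,L)}{G_{1/3}(0,L)}\ge\frac{\log3}{\log L}\,\log\frac{G_1(0,L)}{G_{1/L}(0,L)}\ge\frac{c\sqrt L}{\log L}-C.$$
Together with (22), this gives $\log G_1(0,L)\ge1$ for large $L$. Fix such an $L$, and then choose $\sigma_0$. ∎

## 5. From finite-time growth to Lyapunov exponents

In this section, constants depend only on $g$ and $\sigma$ unless indicated otherwise. The time $T$ is large and is fixed before $N\to\infty$.

Let $G(s,t)$ denote (5) for the kernel $\operatorname{tr}(D_tD_s)$. It is a continuous function of $\operatorname{emp}(X)$. By Theorem 2, any open condition satisfied by all mean-field solutions holds for $\operatorname{emp}(X)$ with probability tending to one. Its conditional probability given $J$ then tends to one in probability.

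### 5.1 The upper bound in Theorem 3

Let $k=\lceil\varepsilon N\rceil$. For $J\in\mathcal J_N$, Lemma 2(b) and the bound $\|U(T,0)\|\le e^{CT}$ give
$$\log\|\wedge^kU(T,0)\|\le k\big(\tfrac12\log G(0,T)+C\log T\big)+o(N).$$
We always have $\log G(0,T)\le CT$, and $\log G(0,T)\le2T(\lambda_++\eta/2)$ with probability tending to one. The upper bound follows from (3) and $k\lambda_k\le\lambda_1+\dots+\lambda_k$.

### 5.2 The lower bound in Theorem 3

Set
$$t_1=T^{-3},\qquad\beta=T^{-6},\qquad\theta=T^{-18},\qquad k=\lfloor T^{-17}N\rfloor,\qquad\Gamma=e^{(\lambda_--\eta)T}.$$
Call a vector $v$ *spread* if at least $\alpha N$ of its coordinates satisfy $|v_i|\ge\beta\|v\|_N$. We treat spread and nearly sparse vectors separately, as in [20].

For $s\in\{0,t_1\}$, call a site $i$ *sensitive* if
$$|\varphi''(X_i(s))|\ge c_0,\qquad |X_i(s+\theta)-X_i(s)|\le c_0/8.$$
Let $\mathcal G_s$ be the event that $G(s+\theta,T)\ge\Gamma^2$ and that all but $\alpha N/4$ sites are sensitive.

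Mean-field solutions have variances in $[\sigma^2/2,\sigma^2/2+g^2]$, and their increments over time $\theta$ have variance at most $C\theta$. Thus $\mathbb P(\mathcal G_s)\to1$ for a small constant $c_0$ and all large $T$.

**Lemma 6.** Let $J\in\mathcal J_N$. Let $V$ be a $k$-dimensional subspace determined by the trajectory up to time $s$. On $\mathcal G_s$, outside an event of conditional probability $o(1)$ given $J$,
$$\|U(T,s)v\|_N\ge T^{-34}\,\Gamma\,\|v\|_N\qquad\text{for every spread }v\in V.$$
The $o(1)$ is uniform in $J$ and $V$.

*Proof.* Take $s=0$; the other case is identical. Let $\tilde P$ be the law obtained by switching off the drift $gJ\varphi(X)$ during $(0,\theta)$. By Girsanov's theorem and Cauchy–Schwarz, every event $\mathcal B$ satisfies

$$\mathbb P(\mathcal B\mid J)\le e^{C\theta N}\tilde P(\mathcal B)^{1/2}. \tag{24}$$

Under $\tilde P$, condition on the trajectory outside $(0,\theta)$, and assume $\mathcal G_0$. This fixes $V$, $M=U(T,\theta)$ and $G=G(\theta,T)$. Inside the window, the coordinates are independent Ornstein–Uhlenbeck bridges.

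Obtain $M'$ from $M$ by setting to zero the $o(N)$ exceptional singular values in Lemma 2(b). Then $\|Mw\|\ge\|M'w\|$ for all $w$, and $\|M'\|\le CT^2\sqrt G$. Lemma 2(a) remains true for $M'$.

In operator norm,
$$U(\theta,0)=(1-\theta)I+gJ\operatorname{diag}(d_i)+O(\theta^2),\qquad d_i=\int_0^\theta\varphi'(X_i(t))\,dt.$$
Each $d_i$ is $C\theta^{3/2}$-Lipschitz in the Cameron–Martin norm of its bridge.

At a sensitive site, $\operatorname{Var}d_i\ge c\theta^3$. To see this, let $Y=\int_0^\theta X_i(t)\,dt$, so that $\operatorname{Var}Y\ge c\theta^3$. Gaussian integration by parts gives
$$\operatorname{Cov}(d_i,Y)=\int_0^\theta E\varphi''(X_i(t))\,\operatorname{Cov}(X_i(t),Y)\,dt.$$
The covariances in the integrand are nonnegative. Since $|\varphi'''|\le2$, the factor $E\varphi''(X_i(t))$ has constant sign and modulus at least $c_0/2$ when $T$ is large. Cauchy–Schwarz gives the claimed variance bound.

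Fix a spread $v$ with $\|v\|_N=1$. The set $I$ of sensitive sites with $\beta\le|v_i|\le2/\sqrt\alpha$ has at least $\alpha N/2$ elements. Condition also on the bridges outside $I$, and put
$$F=\big\|M'\big((1-\theta)v+gJ\operatorname{diag}(d_i)v\big)\big\|_N.$$
By independence and Lemma 2(a),
$$EF^2\ge\frac{g^2}N\sum_{i\in I}v_i^2\operatorname{Var}(d_i)\,|M'Je_i|^2\ge c\beta^2\theta^3G.$$
As a function of the bridges in $I$, $F$ has Lipschitz constant at most $CT^2\theta^{3/2}\sqrt{G/N}$. Gaussian concentration therefore gives
$$F\ge c\beta\theta^{3/2}\sqrt G=cT^{-33}\sqrt G,$$
except with probability at most $\exp(-c\beta^2N/T^4)=\exp(-cNT^{-16})$.

The spread unit vectors of $V$ contain a $\theta^2$-net of size at most $\exp(CNT^{-17}\log T)$. Passing to this net and restoring the $O(\theta^2)$ remainder changes $F$ by at most
$$C\theta^2\|M'\|\le CT^{-34}\sqrt G.$$
For large $T$, a union bound shows that the failure event has $\tilde P$-probability at most $\exp(-cNT^{-16})$. Since $\theta=T^{-18}$, inequality (24) finishes the proof. ∎

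Let $\bar D=t_1^{-1}\int_0^{t_1}D_t\,dt$, and call a site *saturated* if $\bar D_{ii}<T^{-2}$. Since $\varphi'(x)\ge e^{-2|x|}$, a saturated site satisfies
$$t_1^{-1}\int_0^{t_1}|X_i(t)|\,dt>\log T.$$
Under any mean-field solution this has probability at most $Ce^{-c\log^2T}$. Hence there are at most $k/T$ saturated sites, with probability tending to one.

Let $V$ be any $k$-dimensional subspace determined by the past at time 0. Let $V'\subset V$ consist of the vectors that vanish at the saturated sites. Its codimension in $V$ is at most $k/T$.

Suppose that a unit vector $v\in V'$ is not spread. Keeping only its coordinates of modulus at least $\beta$ gives a vector $v'$ with fewer than $\alpha N$ nonzero coordinates and $\|v-v'\|_N\le\beta$. Thus, in the norm $\|\cdot\|_N$,
$$U(t_1,0)v=(1-t_1)v'+gt_1J\bar Dv'+O(T^{-6}),\qquad\|\bar Dv'\|_N\ge T^{-2}/2.$$
By Lemma 1(b), the second term has modulus at least $cT^{-5}$ on at least $3N/8$ sites outside the support of $v'$. The error exceeds half this value on only $O(N/T^2)$ sites. So $U(t_1,0)v$ is spread.

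Apply Lemma 6 to $V$ at time 0 and to $U(t_1,0)V$ at time $t_1$. Every $v\in V'$ then satisfies $\|U(T,0)v\|_N\ge T^{-35}\Gamma\|v\|_N$. Every singular value of $U(T,0)$ is at least $e^{-CT}$. By the min–max principle, the volume expansion of $V$ satisfies

$$\log\operatorname{vol}\big(U(T,0)|_V\big)\ge k(\log\Gamma-C\log T). \tag{25}$$

Given $J$, this fails with probability at most $p_N(J)$, where $p_N(J)\to0$ in probability and the bound does not depend on $V$. When it fails, the left side is still at least $-CTk$.

Fix a subspace $V_0$ and apply (25), shifted in time, to each of the subspaces $U(nT,0)V_0$. Logarithmic volume expansions add. By stationarity and (3),
$$\frac1k\sum_{i\le k}\lambda_i\ge\lambda_--\eta-\frac{C\log T}T-Cp_N(J).$$
For large $T$, the right side is at least $\lambda_--2\eta$ with probability tending to one. Since $\lambda_1\le3g$, a fixed positive fraction of these $k$ exponents are at least $\lambda_--3\eta$. As $\eta$ is arbitrary, Theorem 3 follows. ∎

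Theorem 3 and Proposition 5 prove **Theorem 1(a)**.

### 5.3 Proof of Theorem 1(b)

Here the constants do not depend on $\sigma$. For $g<1$, equation (4) gives $\sup_tq_t\le\sigma^2/2+g^2\sup_tq_t$. Put $\Delta_t=I-D_t$. Since $1-\varphi'(x)\le x^2$, Theorem 2 implies that

$$\int_0^T\operatorname{tr}\Delta_t\,dt\le CT\sigma^2 \tag{26}$$

with probability tending to one.

Bai and Yin [3] proved that $\limsup_N\|J^n\|\le n+1$ almost surely for each $n$. Thus $S_t=e^{t(gJ-I)}$ satisfies
$$\|S_t\|\le(1+gt)e^{(g-1)t}+o(1)\quad\text{on }[0,T].$$
Expand $U(T,0)$ in a Dyson series around $S_t$, with perturbation $-gJ\Delta_t$. The terms of order zero and one have norm at most $CT^3e^{(g-1)T}$. Each higher term contains a factor $\Delta_tS_{t-s}J\Delta_s$.

Fix $n\ge1$ and Euclidean unit vectors $v,w$. The variable $v\cdot J^nw$ has mean $(v\cdot w)\,\mathbb E\operatorname{tr}J^n=o(1)$. On $\{\|J\|\le3\}$ it is Lipschitz in $J$, with a constant independent of $N$. Gaussian concentration and a net of sparse vectors, as in Lemma 1(b), now give the following. For each $\epsilon>0$ there is $\alpha'>0$ such that, with probability tending to one,
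$$\|PS_tJP'\|\le\epsilon$$
for all $t\le T$ and all coordinate projections $P,P'$ of rank at most $\alpha'N$.

If $\operatorname{tr}\Delta_t\le\alpha'\epsilon$, then at most $\alpha'N$ entries of $\Delta_t$ exceed $\epsilon$. For two such times $s<t$ we get $\|\Delta_tS_{t-s}J\Delta_s\|\le C_T\epsilon$. By (26), the other times have measure at most $CT\sigma^2/(\alpha'\epsilon)$. So the terms of order at least two have total norm at most
$$C_T\Big(\epsilon+\frac{\sigma^2}{\alpha'\epsilon}\Big).$$

Choose $T$ large, then $\epsilon$ small, and then $\sigma$ small. With probability tending to one, $\|U(T,0)\|\le e^{(g-1+\eta/2)T}$. Also $\|U(T,0)\|\le e^{CT}$ whenever $\|J\|\le3$. Formula (3) with $k=1$ completes the proof. ∎

## 6. The full spectrum in discrete time

### Proof of Theorem 4(a)

We first record three facts.

**(i) All minors of $J$ are at least $e^{-CN}$ in modulus, with probability tending to one.**

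The modulus of a $k\times k$ minor is distributed as $N^{-k/2}$ times a product of independent chi variables with $1,\dots,k$ degrees of freedom. Its moment of order $-1/2$ is at most $C^k(N^k/k!)^{1/4}\le e^{CN}$. Apply Markov's inequality and a union bound over at most $4^N$ minors.

Fix such a $J$ with $\|J\|\le3$. Then also $\|\wedge^kJ^{-1}\|\le3^N/|\det J|\le e^{CN}$.

**(ii) A multi-affine polynomial in the gains is rarely small.**

Let $d_1,\dots,d_m$ be independent copies of $\varphi'(\gamma)$. Let $p$ be affine in each variable, and let $p_*\ne0$ be any one of its coefficients. Then, for an absolute constant $B$,

$$E|p(d_1,\dots,d_m)|^{-1/4}\le B^m|p_*|^{-1/4}. \tag{27}$$

Indeed, $\tanh\gamma$ has a bounded density and $\varphi'=1-\tanh^2$, so $\sup_aP(|d_1-a|\le\epsilon)\le C\sqrt\epsilon$. This gives $E|ad_1+b|^{-1/4}\le B\max(|a|,|b|)^{-1/4}$, and (27) follows by induction.

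**(iii) Two consecutive states retain entropy given all the others.**

Condition on $(X_t)_{t\ne0,1}$. The conditional law of $(X_0,X_1)$ has expected relative entropy at most $CN$ with respect to the standard Gaussian law on $\mathbb R^{2N}$.

Indeed, by the Markov property and the chain rule, this quantity is at most the expected relative entropy of $(X_0,X_1,X_2)$ given $X_{-1}$, with respect to the standard Gaussian law on $\mathbb R^{3N}$. The latter is at most $CN$, because the transitions are Gaussian with covariance $\sigma^2\delta I$ and $\mathbb E_J\|X_0\|_N^2\le C$.

**Combining the three facts.** Let $\omega$ be a unit $k$-vector determined by $(X_t)_{t<0}$, and put $M=U(T+2,2)$. Both are fixed by the conditioning in (iii). Choose sets $S,S'$ of $k$ coordinates such that
$$|\omega_S|\ge2^{-N/2},\qquad |\wedge^k(MJ)e_{S'}|\ge2^{-N/2}\|\wedge^k(MJ)\|.$$
Let $\omega'$ be the unit vector in the direction of $\wedge^k(MJ)e_{S'}$, and set
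$$p=\big\langle\omega',\ \wedge^kU(T+2,0)\,\omega\big\rangle.$$

Each diagonal entry of $D_0$ or $D_1$ enters through a rank-one perturbation, so $p$ is affine in each of these $2N$ variables. The coefficient of $\prod_{i\in S}(D_0)_{ii}\prod_{i\in S'}(D_1)_{ii}$ is
$$p_*=(\delta g)^{2k}\,|\wedge^k(MJ)e_{S'}|\,\det J_{S',S}\ \omega_S.$$
By (i), $|p_*|\ge e^{-CN}\|\wedge^kM\|$. The entropy inequality, together with (ii) and (iii), gives $\mathbb E_J\log(|p_*|/|p|)\le CN$. Hence
$$\mathbb E_J\log|\wedge^kU(T+2,0)\,\omega|\ge\mathbb E_J\log\|\wedge^kU(T,0)\|-CN.$$

Apply this to the normalized images of a fixed $k$-vector over successive blocks of length $T+2$. By (3),
$$(T+2)\sum_{i\le k}\lambda_i\ge\mathbb E_J\log\|\wedge^kU(T,0)\|-CN.$$
Since $\sum_{i\le k}\lambda_i\le CN$, this proves the second inequality in (a). The first is part of (3). ∎

### Proof of Theorem 4(b)

The variances of a mean-field solution satisfy $q_{t+1}=\Psi(q_t)$ for all $t\in\mathbb Z$, where
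$$\Psi(q)=\sigma^2+g^2E\varphi(\sqrt q\gamma)^2.$$
The map $\Psi$ is increasing and $\Psi(q)/q$ is strictly decreasing, so there is a unique fixed point $q$. For every $n$,
$$\Psi^n(\sigma^2)\le q_t\le\Psi^n(\sigma^2+g^2).$$
Both bounds converge to $q$, so $q_t=q$. By Theorem 2, the spectral law of each $D_t$ converges in probability to the law of $d$.

Compute the moments of $U(T,0)^*U(T,0)$ by Lemma 1. In the relevant words, give $D_t$ height $t$. Each letter $\mathbf c^*$ raises the height by one and each letter $\mathbf c$ lowers it by one. A noncrossing pair encloses equally many letters of each kind. It therefore joins two letters belonging to the same time step, and each face contains copies of at most one $D_t$.

The moments are thus the same as when all the factors at different times are free. The squared singular values have limiting law $\varrho^{\boxtimes T}$, where $\varrho$ is the free multiplicative convolution of the Marchenko–Pastur law with the law of $g^2d^2$.

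We use the law of large numbers for free multiplicative convolution [25, 13], which goes back to Newman's formula [18]. It states that the image of $\varrho^{\boxtimes T}$ under $x\mapsto x^{1/T}$ converges weakly to the law whose $(1-u)$-quantile is $1/S_\varrho(-u)$. Here $S_\varrho$ is the $S$-transform. By its definition and multiplicativity,
$$S_\varrho(-u)=\frac1{1-u}\cdot\frac{1-u}{g^2u\,s(u)}=\frac1{g^2u\,s(u)}.$$

Since $\varphi'(x)\ge e^{-2|x|}$, fact (i) gives
$$-CT-2\sum_{0\le t<T}\|X_t\|_N\le\frac1N\log\|\wedge^kU(T,0)\|\le CT.$$
These bounds allow us to pass to expectations as $N\to\infty$. As $T\to\infty$, the top $u$-fraction of the rescaled logarithmic quantiles stays uniformly bounded, for each $u<1$. Let $N\to\infty$ and then $T\to\infty$ in part (a). We obtain
$$\frac1N\sum_{i\le uN}\lambda_i\to\int_0^u\tfrac12\log\big(g^2w\,s(w)\big)\,dw\quad\text{in probability}.$$
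The exponents are ordered and the integrand is continuous, so the asserted limit of $\lambda_{\lceil uN\rceil}$ follows.

Finally,
$$u\,s(u)=E\frac{d^2s(u)}{d^2+s(u)}$$
is strictly decreasing in $u$ and tends to $Ed^2$ as $u\downarrow0$. This gives the threshold $g^2Ed^2=1$. ∎
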